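# The diffractive problem on a curved edge of arbitrary angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study singularities of solutions of the Dirichlet wave equation at rays tangent to a curved edge of codimension two. The metric is smooth and Lorentzian, with no symmetry, and the edge may be convex, re-entrant, or the rim of a screen. We show that Sobolev singularities cannot travel along the edge unless its curvature vector lies in an explicit cone, and that this cone is optimal. For at most two exceptional directions of the curvature vector, a face is assumed totally geodesic. The result covers edges, such as the rim of a disc or of an aperture, that trap multiply diffracted rays at every scale. The main step shows that each return to the edge costs a fixed power of the frequency, uniformly down to glancing.

**Contents.** 1. Introduction. 2. Statement of the problem. 3. The model problem on a sector. 4. Reduction to a semiclassical estimate. 5. Preparations: a phase space measure. 6. Proof of the semiclassical estimate. 7. Main results on wavefront sets.

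## 1. Introduction

A singularity that grazes a smooth strictly convex obstacle leaves it at once and does not enter the shadow. Friedlander [F] proved this for a model, Melrose [M] and Taylor [T] proved it in general, and it is part of the theorem of Melrose and Sjöstrand [MS].

For edges and corners there are propagation theorems of Lebeau [L] in the analytic category, and of Vasy [V] and Melrose–Vasy–Wunsch [MVW1] in the smooth category. They allow a singularity tangent to an edge to stay on it, whatever the curvature. The finer results of [GLb, MVW2] concern rays transversal to the edge. Vasy [V, §1] asked whether there is a diffractive improvement at tangent rays in higher codimension. With this motivation, Pham [P] treated a translation invariant model on an asymptotically anti-de Sitter space, regarded as an edge without an angular variable. Here we treat actual edges.

Locally the domain is $K_x\times\mathbb R^d_y$, where $K\subset\mathbb R^2$ is a sector of angle $\alpha\in(0,2\pi]$, $\alpha\ne\pi$, and the edge $Y=\{x=0\}$ is timelike. For $j=1,2$, let $e_j$ be the unit vector along the $j$th face of $K$, and let $n_j$ be its unit normal pointing into $K$.

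A *glancing point* is a null covector $q\in T^*Y\setminus0$. It determines a null geodesic of $Y$, whose curvature vector in the ambient space we write as $-F$. Thus $F\in\mathbb R^2$ is the acceleration of the tangent free ray relative to the edge. With $\mathbb R_+=[0,\infty)$, put
$$N=\mathbb R_+n_1+\mathbb R_+n_2\quad(\alpha<\pi),\qquad N=\mathbb R_+n_1\cup\mathbb R_+n_2\quad(\alpha>\pi).$$
Our hypotheses at $q$ are:

**(A)** $-F\notin N$.

**(B)** If $-F$ is a positive multiple of $e_j$, then the $j$th face is totally geodesic near the base point of $q$.

Solutions, wavefront sets and rays are defined in Section 2.

**Theorem 1.1 (Diffractive theorem).** *Let $u$ be a solution and $q$ a glancing point satisfying* (A) *and* (B). *If $q\in\mathrm{WF}^s(u)$ for some $s$, then $\mathrm{WF}(u)$ contains a ray, defined for $-\tau_0<\tau<0$, that tends to $q$ as $\tau\to0$ and satisfies $|x(\tau)|\ge c\tau^2$ with $c>0$. The same holds with time reversed.*

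So if no singular ray comes in to $q$ from off the edge, then $u$ is microlocally in every Sobolev space at $q$. Nothing is assumed at earlier points of the edge.

**Theorem 1.2 (Optimality).** *In each of the following cases there is a solution $u$ such that $q\in\mathrm{WF}^s(u)$ for some $s$, and $\mathrm{WF}(u)$ consists only of glancing points of the edge:*

1. *for every metric, if $-F$ is in the interior of $N$;*
2. *for some metric with the given $\alpha$ and $F$, whenever $-F\in N$.*

**Corollary 1.3 (No edge waves).** *Assume* (A) *and* (B). *If $\mathrm{WF}(u)$ consists near $q$ only of glancing points of the edge, then $q\notin\mathrm{WF}(u)$.*

**Corollary 1.4 (Obstacles and screens).** *In $\mathbb R^3$, consider a planar screen, or a convex obstacle with two transversal faces, each planar or of positive curvature. Let $q$ be a glancing point at which the edge has nonzero curvature. If the tangent line to the edge brings no singularity to $q$, then $q\notin\mathrm{WF}^s(u)$ for all $s$.*

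The circular aperture shows the difficulty. The tangent line to its rim runs into the screen, which at a smooth boundary would signal gliding. Moreover, a wave can follow any polygon inscribed in the rim, diffracting at each vertex. These paths accumulate on the rim, so no escape function increases along all diffractive rays. That repeated diffraction improves regularity is known for isolated corners and cone points, from Burq [B] and Baskin–Wunsch [BW]. We need this uniformly as the sides of the polygon shrink, and when the rays bounce along a face between diffractions.

The conclusion of Theorem 1.1 concerns each $\mathrm{WF}^s$, whereas $\mathrm{WF}$ is the closure of their union. In the aperture example one expects ever weaker singularities on ever finer polygons, and hence that the closure can contain the rim. We do not prove this.

The paper has three parts.

1. Sections 2 and 3 set up the problem and its model, a Stark operator on a sector.
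2. Sections 4–6 prove a semiclassical estimate that gains a fixed power of the frequency.
3. Section 7 proves the results above.

**Remark 1.5 (Open problems).** Hypothesis (B) is used only in Lemma 6.1, and we do not know whether it can be dropped. Neumann conditions and corners of codimension at least three are not treated here.

## 2. Statement of the problem

Let $K=\{(r\cos\theta,r\sin\theta):r>0,\ 0<\theta<\alpha\}$. Its closure $\overline K$ is taken in polar coordinates, so that for $\alpha=2\pi$ the two sides of the slit are different faces. Let $g$ be a smooth Lorentzian metric near $0\in\mathbb R^{2+d}$, $d\ge2$, with $Y$ timelike.

After a linear change of $x$, and a change of $y$ by terms linear in $x$, half the dual metric is
$$p=p_Y(y,\eta)+\tfrac12G\xi\cdot\xi+p_1\cdot\xi+p_2,\qquad G(0)=I,\qquad p_1=p_2=0\ \text{ at }x=0. \tag{2.1}$$
Here $G,p_1,p_2$ do not depend on $\xi$. The glancing point $q$ lies over $y=0$, and $F=-\partial_xp_2(0,q)$.

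A *solution* is a function $u\in H^1_{0,\mathrm{loc}}$, defined near $0$, with $(\Box_g+V)u=f$. Here $V$ is real and smooth, all $\partial_y^\beta f$ are in $L^2_{\rm loc}$, and $f$ is smooth up to the faces away from $Y$.

Away from $Y$, $\mathrm{WF}$ is the usual boundary wavefront set. For $q\in T^*Y\setminus0$, we write $q\notin\mathrm{WF}^s(u)$ if
$$\chi(x)A(y,D_y)u\in L^2(K;H^s(\mathbb R^d))$$
for some $A$ of order zero elliptic at $q$ and some $\chi$ equal to $1$ near $0$. We write $q\notin\mathrm{WF}(u)$ if one choice works for all $s$.

A *ray* is a Melrose–Sjöstrand generalized bicharacteristic in $x\ne0$. It follows $H_p$, except that nonnegative multiples of $n_j$ are added to $\xi$ on the $j$th face, by reflection or gliding. We use two facts from [MS] and [H, §24.3 and Theorem 24.5.3]:

- Each point of $\mathrm{WF}(u)$ off the edge lies on a ray in $\mathrm{WF}(u)$, which can be continued as long as it stays off the edge.
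- Locally uniform limits of rays are rays.

## 3. The model problem on a sector

The model Hamiltonian is
$$p_0=-E+\tfrac12|\xi|^2-F\cdot x .$$
It describes a particle of energy $E$ falling in $K$ under the force $F$. We assume (A) and (B) through the end of Section 6.

**Lemma 3.1.** *One of the following holds.*

(I) *There is a unit vector $v$ with $F\cdot v>0$, $v\cdot n_j\ge0$ for $j=1,2$, and $K+\mathbb R_+v\subset K$.*

(II) *$\alpha>\pi$, $F\cdot e_1>0$ and $F\cdot e_2>0$.*

*Proof.* If $\alpha<\pi$, (A) says that some $F\cdot e_j$ is positive. Take $v=e_j$. If $\alpha>\pi$ and some $F\cdot e_j$ is negative, take $v=-e_j$.

Otherwise $\alpha>\pi$ and both products are nonnegative. Suppose $F\cdot e_1=0$. Then (A) gives $F=|F|n_1\neq 0$, and $F\cdot e_2=|F|\sin\alpha\ge0$ forces $\alpha=2\pi$. But then $-F\in\mathbb R_+n_2$, contrary to (A). ∎

We define *escape pairs* $(v,\Gamma)$. In case (I) there is one, with $\Gamma=\overline K\cap\{v\cdot x\ge0\}$. In case (II) there are two: $v=e_j$, with $\Gamma$ the closed quadrant adjacent to the $j$th face. Allowing $r=0$ in polar coordinates, put
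$$\mathcal G=\{(r,\theta,\xi):\ \theta\text{ is a direction in }\Gamma\text{ and }v\cdot\xi<0,\text{ for some escape pair}\}.$$

Removing the sets $\Gamma\cap\{v\cdot x>0\}$ from $\overline K\setminus0$ leaves at most two closed sectors $D$, possibly of angle zero. Each contains at most one face. Such a face occurs only in case (I), and has $v\cdot e_j\le0$. Since $F\cdot v=(v\cdot e_j)(F\cdot e_j)+(v\cdot n_j)(F\cdot n_j)$ is positive,
$$\text{a face in }D\text{ has }F\cdot n_j>0\ \text{ or }\ F\cdot e_j<0. \tag{3.1}$$

**Lemma 3.2.** *There is a smooth positive function $\varrho$ on $\overline K\setminus0$, homogeneous of degree two, with $n_j\cdot\nabla\varrho\ge0$ on the faces, such that $B=\xi\cdot\nabla\varrho$ satisfies*
$$H_{p_0}B\ge cr-C|E|\quad\text{on }p_0=0 .$$

*Proof.* Let $\hat\theta$ be the angular unit vector. Choose $a(\theta)$ with $a'(0)\ge0\ge a'(\alpha)$ and with $a'F\cdot\hat\theta>0$ in the directions where $F\cdot x=0$. This is possible because, by (A), $F\cdot e_j=0$ implies $F\cdot n_j>0$.

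Take $\varrho=\frac12r^2(1+c'a)$ with $c'>0$ small. Using $F\cdot x=\frac12|\xi|^2-E$, we get
$$H_{p_0}B\ge|\xi|^2-2|E|+\tfrac12c'r\,a'F\cdot\hat\theta .$$
Near the directions where $F\cdot x=0$, the last term is at least $cr$. Elsewhere $r\lesssim|F\cdot x|\lesssim|\xi|^2+|E|$, which suffices for small $c'$. ∎

**Lemma 3.3.** *Let $L\ge1$ and $|E|\le L$. If $u\in H^1_0(K)$ is supported in $r\le L$, then*
$$\|u\|\le CL^5\,\big\|(\tfrac12GD_x\cdot D_x-F'\cdot x-E)u\big\|_{H^{-1}},$$
*uniformly for constant $(G,F')$ near $(I,F)$.*

*Proof.* A linear change of variables reduces to $G=I$ and preserves cases (I) and (II). Write $F$ for $F'$, $\phi$ for the function inside the norm on the right, and $\mathcal Q$ for the quadratic form of the operator.

It suffices to prove $\|u\|\lesssim L^4\|\phi\|_{L^2}$. For the general case, apply this to $u-\chi(x/L)(1-\frac12\Delta)^{-1}\phi$, with the Dirichlet Laplacian and a cutoff $\chi$ equal to $1$ near the unit disc. So assume $\|u\|=1$ and $\|\phi\|\le1$. Then $\|\nabla u\|^2\lesssim L$.

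*Case* (I). The translate $u_\tau=u(\cdot-\tau v)$ is in $H^1_0$ for $0<\tau\le1$, and $\mathcal Q(u_\tau)=\mathcal Q(u)-\tau F\cdot v$. Hence
$$-CL^2\tau^2\le\mathcal Q(u_\tau-u)\le-\tau F\cdot v+4\|\phi\|.$$
Take $\tau=cL^{-2}$.

*Case* (II). Rotate so that $F=(0,-|F|)$. Both faces then lie in $x_2<0$. Let $A$ be a Lipschitz vector field whose flow preserves $K$, and put $u_\tau=u\circ e^{\tau A}$. We have
$$\mathcal Q(u_\tau)-\mathcal Q(u)=2\,\mathrm{Re}\langle\phi,u_\tau-u\rangle+\mathcal Q(u_\tau-u),\qquad\mathcal Q(u_\tau-u)\ge-O(\tau^2).$$
Using both signs of $\tau$ gives $\mathcal Q':=\partial_\tau\mathcal Q(u_\tau)|_{\tau=0}=2\,\mathrm{Re}\langle\phi,A\cdot\nabla u\rangle$. On the other hand, changing variables gives
$$\mathcal Q'+\mathcal Q(u)=\int_{x_2>0}|\partial_1u|^2+\int_{x_2<0}\Big(\tfrac12|\nabla u|^2+(E+2|F||x_2|)|u|^2\Big)\quad\text{for }A=(x_1,\min(x_2,0)),$$
$$\mathcal Q'+3\mathcal Q(u)=\tfrac32\|\nabla u\|^2-E\quad\text{for }A=x.$$
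Use the first identity if $E\ge0$ and the second if $E<0$. Either way $\|\partial_1u\|^2\lesssim L^{3/2}\|\phi\|$. Poincaré's inequality $1\lesssim L\|\partial_1u\|$ finishes the proof. ∎

## 4. Reduction to a semiclassical estimate

### 4.1. Normal form and scaling

Choose canonical coordinates on $T^*Y$ centred at $q$, consisting of a conjugate pair $(t,-E)$ with $p_Y=-E$ and remaining variables $w$. Conjugate $h^2(\Box_g+V)$ by $|g|^{1/4}$ and by a microlocally unitary semiclassical Fourier integral operator in $y$ that quantizes these coordinates.

Up to a constant factor we obtain a symmetric operator $P$. It is differential in $x$ and pseudodifferential in the other variables, and its symbol still has the form (2.1). The solution becomes a family $u_h$ satisfying the Dirichlet condition, with $Pu_h=O(h^\infty)$ microlocally near $(x,t,E,w)=0$. We work near that point and omit $O(h^\infty)$ errors.

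Let $\Sigma=\{p=0,\ x\in\overline K\setminus0\}$. On $\Sigma$ we have $|\xi|^2\lesssim r+|E|$. Rescaling *at scale $\varepsilon$* means dividing $(x,\xi,E)$ by $(\varepsilon^2,\varepsilon,\varepsilon^2)$ and using $H=\varepsilon H_p$. On bounded sets of the new variables,
$$\varepsilon^{-2}p=p_0+o(1),\qquad H=\xi\cdot\partial_x+F\cdot\partial_\xi+o(1),\qquad H(t,E,w)=O(\varepsilon). \tag{4.1}$$
Here $o(1)$ means small in $C^\infty$ when $\varepsilon,t,w$ are small.

### 4.2. The incoming set

Put $\ell=\varrho^{1/4}$ and $b=B/\ell^3$. By Lemma 3.2 and (4.1), there are small $c_0,c_1>0$ such that on $\Sigma\cap\{|E|\le c_1\ell^2\}$,
$$H_p\ell=b/4+o(1),\qquad\text{and}\qquad\ell H_pb\ge c\ \text{ where }|b|\le2c_0 .$$
Set $\tilde\ell=\ell e^{-\beta(b)}$, where $\beta'\ge0$ is supported in $(-2c_0,2c_0)$ and is large on $[-c_0,c_0]$. For small $c_2$ define
$$\mathcal I=\Sigma\cap\{b\le c_0,\ |E|\le c_2\tilde\ell^2\}.$$
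On $\mathcal I$ we have $H_pE=O(\ell^2)$, and therefore
$$H_p\tilde\ell\le-c,\qquad H_pb>0\ \text{ if }b\ge0,\qquad H_p(|E|/\tilde\ell^2)>0\ \text{ if }|E|\ge\tfrac12c_2\tilde\ell^2. \tag{4.2}$$
Adding a positive multiple of $n_j$ to $\xi$ on the $j$th face does not decrease $b$ and does not increase $\tilde\ell$.

### 4.3. The estimate

We will choose $1\gg\kappa\gg\kappa_1\gg\kappa_2>0$, in this order. Put
$$\varepsilon_*=h^{1/3-\kappa},\qquad R=h^{-\kappa_1},\qquad\delta=h^{\kappa_2},\qquad\Lambda=\delta^{-1/8}.$$
Fix a function $\hat\varepsilon(x,E)\asymp(r+|E|)^{1/2}$, smooth off $(0,0)$ and homogeneous of degree $\frac12$. We require it to equal $\ell$ where $|E|\le c_1\ell^2$, and to be independent of $x$ where $r\ll|E|$. Define the weight
$$\nu=\frac{\hat\varepsilon}{r+\Lambda h/\hat\varepsilon}.$$
Let $\nu_{C_0}$ equal $\nu$ where $\hat\varepsilon\ge C_0\varepsilon_*$, and $1$ elsewhere. Functions of $(x,E)$ act as multipliers, with $E=-hD_t$.

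**Proposition 4.1.** *Suppose that $\mathrm{WF}(u)$ does not meet $\mathcal I$ near $q$. There is $\gamma>0$ with the following property. If*
$$\|\nu_{C_0}^{1/2}\mathrm{Op}(\varphi_0)u_h\|=O(h^s)$$
*for some $C_0$ and some cutoff $\varphi_0(x,t,E,w)$ equal to $1$ near $0$, then the same holds with $s+\gamma$, for another such constant and cutoff.*

**Main idea.** At scale $\varepsilon$ the effective Planck constant is $\hbar=h/\varepsilon^3$. Lemma 3.3 handles the scales below $\varepsilon_*$. Above it, $\hbar\le h^{3\kappa}$, and energy follows rays up to a power of $h$, except within about $\Lambda$ wavelengths of the tip $x=0$.

A ray that reaches the tip comes from the incoming region, unless its direction lies in a set of measure $O(\delta^{1/2})$. But only $O(\Lambda)$ angular modes penetrate to the tip, and they cannot concentrate on so few directions. So the tip receives little energy, and diffraction can be treated as an error.

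## 5. Preparations: a phase space measure

Let $U=h^{-s}\mathrm{Op}(\varphi_0)u_h$, so that $\|\nu_{C_0}^{1/2}U\|\lesssim1$. Pairing $PU$ with cutoffs of $U$ bounds $hD_xU/\varepsilon$ by $U$ on a slightly larger set, in each region of scale $\varepsilon$ used below. This includes regions containing the tip.

Take a dyadic partition $\sum_\varepsilon\psi(\hat\varepsilon/\varepsilon)^2=1$. For each $\varepsilon$ take a partition $\sum\chi_Q(x)^2=1$. It consists of a *tip cell* $r\lesssim\Lambda h/\varepsilon$ and of Whitney cells, each of diameter a small multiple of $r$ and meeting at most one face.

A *box* $Q$ is a scale $\varepsilon\ge C\varepsilon_*$, with $C\gg C_0$, together with a Whitney cell. Let $U_Q=\chi_Q\psi(\hat\varepsilon/\varepsilon)U$, extended by zero across the face. Let $M_Q$ be the squared norm of $U$ on a fixed enlargement of the box in $(x,E)$. Then
$$\sum_Q(\varepsilon/r)M_Q\lesssim1. \tag{5.1}$$

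In the coordinates $x/r,\ \xi/\varepsilon,\ \varepsilon t/r,\ E/\varepsilon^2,\ w/(r\varepsilon)^{1/2}$, the operator $\varepsilon^{-2}P$ is semiclassical with parameter
$$\lambda=h/(r\varepsilon)\lesssim\Lambda^{-1}.$$
It is elliptic in $x$, its symbols are uniformly bounded over the box, and its Hamilton field is $(r/\varepsilon)H_p$.

Let $\mu_Q^0=|T_QU_Q|^2$, where $T_Q$ is the isometric Gaussian wave packet transform with widths $\lambda^{1/2}r$ in $x$, $\hbar^{1/2}\varepsilon$ in $t$, and $h^{1/2}$ in $w$. *Box distance* is distance in the variables $x/r,\ \xi/\varepsilon,\ E/\varepsilon^2,\ (t,w)/\varepsilon$.

Discard the part of $\mu^0_Q$ at box distance more than $\lambda^{1/4}$ from $\Sigma$, and move the rest to nearest points of $\Sigma$. Summing over $Q$, and restricting to small $(t,w)$, gives a positive measure $\mu$ on $\Sigma$. The *flux* of a set is the integral of $\nu\,d\mu$ over it. By (5.1) the total flux is $O(1)$.

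We use smooth symbols $m$ supported near $0$, in the region $\hat\varepsilon\ge C_1\varepsilon_*$, $r\ge C_1\Lambda h/\hat\varepsilon$, with $C_1$ large. Let $|m|$ bound $m$ and its first $k$ derivatives along
$$r\partial_x,\quad\hat\varepsilon\partial_\xi,\quad\hat\varepsilon^2\partial_E,\quad\hat\varepsilon\partial_{t,w}$$
near $\Sigma$. Call $m$ *admissible* if it does not increase under reflection from an incoming to an outgoing point over a face. This holds if $n_j\cdot\partial_\xi m\le0$ there.

The next lemma is a quantitative form of the Gérard–Leichtnam transport identity [GL].

**Lemma 5.1.** *There are $k$ and $\gamma_0\in(0,\frac14]$, depending only on $d$, such that:*

(a) *The discarded part of $\mu_Q^0$ has mass $O(\lambda^{1/2}M_Q)$.*

(b) *If $a$ is supported over $Q$ and is affine in $\xi$, with bounded symbols as coefficients, then*
$$\langle\mathrm{Op}(a)U,U\rangle=\int a\,d\mu+O(\lambda^{1/4}M_Q).$$

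(c) *If $m$ is admissible, then*
$$\int(-H_pm)\,d\mu\le C|m|\sup_{\operatorname{supp}m}\Big(\frac h{r\hat\varepsilon}\Big)^{\gamma_0}.$$

*Proof.* Work in the coordinates of one box, with $M_Q=1$. Let $n=x\cdot n_j$ be the normal coordinate of the face. If the box meets no face, the boundary terms below are absent. Elliptic regularity in $x$ bounds $U$ in semiclassical $H^2$ over the box.

Let $U_n=\lambda D_nU|_{n=0}$, and let $c_n>0$ be the coefficient of $\xi_n^2$ in $p$. If $a=a_0+a_1\xi_n$, with $a_0,a_1$ independent of $\xi_n$ and supported over the box, Green's formula and the symbol calculus give
$$\langle\mathrm{Op}(H_pa)U,U\rangle=-\langle\mathrm{Op}(c_na_1)U_n,U_n\rangle+O(\lambda). \tag{5.2}$$

Taking for $a_1$ a nonnegative cutoff gives $\|U_n\|\lesssim1$. So the zero extension satisfies $PU_Q=O(\lambda^{1/2})$ in semiclassical $H^{-1}$, and
$$\int p^2\langle\xi\rangle^{-4}d\mu_Q^0\lesssim\lambda,\qquad\int|\xi|^2d\mu_Q^0\lesssim1 .$$
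Also, $\mu_Q^0$ has Gaussian decay away from the cell and from $\overline K$, and $\partial_Ep$ is close to $-1$. Chebyshev's inequality gives (a). Part (b) follows from (a) and the second bound, since anti-Wick and Weyl quantization agree to $O(\lambda)$ and the cutoffs commute with $\mathrm{Op}(a)$ to $O(\lambda)$.

For (c), multiplying by the partition of unity preserves admissibility. By (5.1) we may therefore assume that $m$ is supported over one box, has bounded support in $\xi$, and has $|m|=1$.

Let $\zeta=\partial_{\xi_n}p$. Then $p=0$ reads $\zeta^2=Z$, with $Z$ independent of $\xi_n$. By Whitney's lemma on even functions, $m=m_0(\zeta^2)+\zeta m_1(\zeta^2)$, where $m_0,m_1$ are smooth on the whole line and are controlled by finitely many derivatives of $m$. Admissibility says that $m_1(Z)\le0$ on the face where $Z\ge0$. Put
$$a=m_0(Z)+\zeta\,m_1(Z)\chi(Z/\lambda^{\gamma_0}),$$
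where $0\le\chi\le1$, $\chi=1$ on $[0,\infty)$ and $\chi=0$ on $(-\infty,-1]$.

Then $a=m$ on $\Sigma$, so $H_pa=H_pm$ on $\Sigma$. Moreover $a_1\le C\lambda^{\gamma_0}$ on the face. By the sharp Gårding inequality, the real part of the right side of (5.2) is at least $-C\lambda^{\gamma_0}-C\lambda^{1-C\gamma_0}$. On the left, divide $H_pa$ by $p$ as a polynomial in $\xi_n$, use the equation, and apply (b) to the remainder. The result is $\int H_pm\,d\mu+O(\lambda^{1/4-C\gamma_0})$. Choose $\gamma_0$ small. ∎

## 6. Proof of the semiclassical estimate

Let $\chi_-$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$, with negative derivative in between. Let $\chi_+=1-\chi_-$.

All estimates are over $|(t,w)|\le\varepsilon_0$ and are uniform in the scales $C_2\varepsilon_*\le\varepsilon\ll\varepsilon_0$. We decrease $\varepsilon_0$ and increase $C_2$ finitely many times. No exponent depends on these constants.

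### Step 1: the incoming region

Let
$$m=\chi_-\Big(\frac b{c_0}\Big)\chi_-\Big(\frac{|E|}{c_2\tilde\ell^2}\Big)\chi_-\Big(\frac{|(t,w)|-C\tilde\ell}{\varepsilon_0}\Big)\chi_+\Big(\frac{\tilde\ell}\varepsilon\Big)\chi_-\Big(\frac\ell{\varepsilon_0}\Big).$$
This symbol is admissible. By (4.2), for large $C$ its first four factors do not increase along $H_p$. The derivative of the last factor is supported in a fixed compact subset of $\mathcal I$ off the edge, where $\mu=O(h^\infty)$ by hypothesis. The fourth factor gives $-H_pm\gtrsim1/\varepsilon$ on a shell $\tilde\ell\asymp\varepsilon$, wherever the other factors equal $1$.

Put $\mathcal I'=\Sigma\cap\{b\le c_0/2,\ |E|\le c_3\ell^2\}$ with $c_3$ small. Lemma 5.1(c) gives
$$\text{the flux of }\mathcal I'\cap\{\ell\asymp\varepsilon\}\text{ is }O(\hbar^{\gamma_0}). \tag{6.1}$$

### Step 2: the innermost region

Let $\varepsilon_1$ be any large constant multiple of $\varepsilon_*$, and let $U_1=\chi_-(\hat\varepsilon/\varepsilon_1)U$. In the variable $X=h^{-2/3}x$, it is supported where $|X|$ and $h^{-2/3}|E|$ are at most $L\asymp h^{-2\kappa}$.

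The commutator of $P$ with the cutoff involves only the shell $\hat\varepsilon\asymp\varepsilon_1$, where $U$ has squared norm $O(\varepsilon_1)$. Hence $h^{-2/3}PU_1=O(L^C\varepsilon_1^{1/2})$ in $H^{-1}_X$.

Apply a wave packet transform in the tangential variables only, with widths $h^{1/6}$ in $t$, $h^{5/6}$ in $E$, and $h^{1/2}$ in $w$. It turns $h^{-2/3}P$ into
$$\tfrac12G(t,w)D_X\cdot D_X-F(t,w)\cdot X-h^{-2/3}E,$$
with an error $O(L^Ch^{1/6})$ from $H^1_X$ to $H^{-1}_X$. Apply Lemma 3.3 for each $(t,E,w)$ and integrate. The squared norm of $U_1$ is $O(h^{1/3-C\kappa})$. We fix $\kappa$ so small that
$$\text{the squared norm of }U\text{ on }\hat\varepsilon\lesssim\varepsilon_*\text{ is }O(h^{1/4}). \tag{6.2}$$

### Step 3: the region $r\lesssim|E|$

Rescale at scale $\varepsilon$ and divide $\mu$ by $\varepsilon$. Flux is now comparable to $\int r^{-1}d\mu$. Lemma 5.1(c) holds with $H$ in place of $H_p$ and with $\lambda=\hbar/r$. The tip cell has radius about $\rho=\Lambda\hbar$.

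It suffices to treat $1\le|E|\le2$ and $r\le R_0$, for an arbitrary constant $R_0$. Since $\varepsilon$ varies, each estimate, once proved, holds on every compact range of $E\neq0$.

**A barrier estimate.** Let $\Omega=\chi_-(B/B_0)\chi_-(r/R_1)$, with $B_0$ large and then $R_1$ large. It is admissible and equals $1$ for $r\le R_0$. Where $B\ge B_0/2$, $r$ is large, so $HB>0$ by Lemma 3.2. On the support of $\Omega$, the second factor varies only within $\mathcal I'$.

Suppose that $m_0\ge0$ is admissible and supported in $r\ge r_0\ge C\rho$, that $-\varphi$ is admissible on $\operatorname{supp}m_0$, and that $|m_0|,|\varphi|\lesssim1$. Suppose also that
$$Hm_0\le0\quad\text{and}\quad H\varphi\ge c$$
on $\Sigma\cap\operatorname{supp}(\Omega m_0)\cap\{\frac12\le|E|\le3\}$, outside a set of flux $\Phi$. Then, over $r\le R_0$ and $1\le|E|\le2$,
$$\int\big(m_0+|Hm_0|\big)\,d\mu\lesssim\Phi+(\hbar/r_0)^{\gamma_0}. \tag{6.3}$$
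The two signs of $E$ may be treated separately.

To prove this, choose $Z(t,E,w)\ge0$ that vanishes for $1\le|E|\le2$, $|(t,w)|\le\varepsilon_0/2$, and is large unless $\frac12<|E|<3$, $|(t,w)|<\varepsilon_0$. By (4.1), $HZ=O(\varepsilon)$. Apply Lemma 5.1(c) to
$$\Omega\,m_0\,e^{-\varphi}\chi_-(\varphi-\sup\varphi+Z).$$
On the exceptional set, and where $r\asymp R_1$, its $H$-derivative is $O(1/r)$, and we use $\Phi$ and (6.1). Elsewhere every factor is nonincreasing along $H$. This gives (6.3).

#### Step 3a: points that come from far away

For an escape pair $(v,\Gamma)$ and constants $0<c'\ll c$, take $\varphi=v\cdot\xi$ and
$$m_0=\chi_+\Big(\frac{-v\cdot\xi}c\Big)\chi_-\Big(\frac{-v\cdot x}{c'r}\Big)\chi_+\Big(\frac{v\cdot x+2c'r}{r_0}\Big).$$
In case (II) keep only the component of the support that meets $\Gamma$. It does not meet the other face.

Both $m_0$ and $-\varphi$ are admissible, and $H\varphi=F\cdot v+o(1)$. Since $H(v\cdot x)\le-c/3$ on the support, the last two factors also decrease along $H$. The last does so at rate about $1/r_0$ on a shell $r\asymp r_0$. Summing (6.3) over dyadic shells, we find that every compact subset of $\mathcal G$ has a neighbourhood $\mathcal G'$ such that
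$$\text{the flux of }\mathcal G'\cap\{r\ge r_0\}\text{ is }O\big((\hbar/r_0)^{\gamma_0}\big)\quad\text{for }r_0\ge C\rho. \tag{6.4}$$

#### Step 3b: few rays return to the tip

Fix $(t,E,w)$ with $E>0$. Let $z(\theta)$ be the point of $p=0$ over $x=0$ at which a ray arrives from the direction $\theta$.

**Lemma 6.1.** *There are $N_0$ and sets $S=S(t,E,w)\subset[0,\alpha]$ of measure $O(\delta^{1/2})$ with the following property. Consider the points with $r\asymp R\hbar$, polar angle $\theta\notin S$, and $(\xi,t,E,w)$ equal to those of $z(\theta)$. If $\kappa_2$ is small, their $\delta^{N_0}$-neighbourhood in box distance has flux $O(\delta)$.*

*Proof.* Put in $S$ all $\theta$ within $\delta^{1/2}$ of $0$ or $\alpha$. Enlarge each sector $D$ of Section 3 slightly to $D'$. Directions outside the $D'$ give points in a compact subset of $\mathcal G$, and (6.4) bounds their contribution by $O(R^{-\gamma_0})$.

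*Following a ray backwards.* For $\theta$ in $D'$, follow the ray backwards from $z(\theta)$ for time $\tau$. Fix a small $\tau_1>0$. For $\tau\le\tau_1$ we have $r\ge c\tau$, and the polar angle stays near $D'$.

Suppose the ray avoids the tip, and let $\tau_0$ be the first time $\ge\tau_1$ at which it lies in some $\Gamma$. Until then it can hit only the face in $D$, and it stays at distance $\gtrsim r$ from any other face. Going backwards, $-v\cdot\xi$ increases at a rate at least $c$, and $\partial_\tau(v\cdot x)=-v\cdot\xi+o(1)$. Hence $\tau_0\le C$. Since $v\cdot x$ vanishes at time $0$ and is nonnegative at $\tau_0$, we also have $-v\cdot\xi\gtrsim\tau_1$ at $\tau_0$. So the endpoint lies in a fixed compact subset of $\mathcal G$.

*Counting returns.* Extend the face in $D$, if there is one, to a full line, and ignore the other faces. Add to $S$ those $\theta$ whose ray meets $r<\delta$ at a time in $[\tau_1,C]$. We show that they have measure $O(\delta^{1/2})$. When there is a face, write $n=x\cdot n_j$ and measure $\theta$ from that face.

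(i) *$D$ contains no face.* The model ray is $x=\sqrt{2E}\,\tau(\cos\theta,\sin\theta)+F\tau^2/2$. As a function of $(\theta,\tau)$, $\tau\ge\tau_1$, it has at most one zero, which is nondegenerate. By (4.1) the returning directions have measure $O(\delta)$.

(ii) *$F\cdot n_j>0$.* Then $H^2n>0$, so $n\gtrsim\delta^{1/2}\tau$. There are no reflections and no returns.

(iii) *$F\cdot n_j=0$.* By (3.1) and (B) the face is totally geodesic. Thus $H^2n$ vanishes where $n=Hn=0$ on the face, and it is $o(1)$ in $C^1$. So $|H^2n|\le o(1)(|n|+|Hn|)$ along the ray up to time $\tau_0$. Again $n\gtrsim\delta^{1/2}\tau$ up to $\tau_0$, and in this case we add nothing to $S$.

(iv) *$F\cdot n_j<0$.* By (3.1), $F\cdot e_j<0$. Describe a point of reflection by its normal speed $\sigma>0$ and its other coordinates $\zeta$, including elapsed time. The next arc is $n=\sigma\tau+\tau^2k_0(\tau,\zeta,\sigma)$ with $k_0=\frac12F\cdot n_j+o(1)$. So the billiard map has the form
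$$(\zeta,\sigma)\mapsto(\zeta+\sigma k_1,\ \sigma+\sigma^2k_2).$$
Here $k_1,k_2$ are smooth down to $\sigma=0$ and differ by $o(1)$ from their model values, and $k_2=0$ in the model.

Write $\sigma=\sigma_0\sigma'$, with $\sigma_0\asymp\theta$ fixed. In $(\zeta,\sigma')$ the map is the identity plus $\sigma_0$ times a map bounded in $C^\infty$. By the discrete Gronwall inequality, its first $C/\sigma_0$ iterates and their inverses are bounded in $C^\infty$, and differ by $o(1)$ from the model iterates.

Let $T_i$ be the time of the $i$th reflection and $X_i$ its position along the face. In the model,
$$T_i=\frac{2i\sqrt{2E}\sin\theta}{|F\cdot n_j|},\qquad\frac{X_i}{T_i}=\sqrt{2E}\cos\theta-\tfrac12|F\cdot e_j|T_i .$$
It follows that for the true flow returns require $\theta<\pi/2$, and that
$$\partial_\theta(X_i/T_i)\le-c/\theta\qquad\text{for }i\theta\asymp1,\ \theta\le\pi/2 .$$
A point with $n<\delta$ is within time $C\delta/\theta$ of a reflection. So a return forces $|X_i|\le C\delta/\theta$ for some $i\asymp1/\theta$. For each $i$ this confines $\theta$ to an interval of length $O(\delta)$. As $\theta\ge\delta^{1/2}$, only $O(\delta^{-1/2})$ values of $i$ occur. This proves the bound on $|S|$.

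*Transport along the other rays.* Let $\theta\notin S$. Up to time $\tau_0$ its ray has $r\gtrsim\delta\tau$, and normal speed $\gtrsim\delta^{1/2}$ at each reflection.

Consider the transversal section $\{p=0,\ x\cdot\xi=0\}$ of the free flow near $z(\theta)$. Let $\Psi_\tau z$ be the backward ray from a point $z$ of this section, taken free for $\tau\ll\delta^{1/2}$. For large $N_1$ define
$$m(\Psi_\tau z)=\chi_-\Big(\frac{|z-z(\theta)|}{\delta^{N_1}}\Big)\chi_-\Big(\frac{|x(z)|}{\delta^{N_1}\tau}\Big)\chi_+\Big(\frac\tau{aR\hbar}\Big)\chi_-\Big(\frac{\tau-\tau_0}{\delta^{N_1}}\Big),\qquad a\asymp1.$$
The second factor keeps the initial part of this tube away from the faces. By (i)–(iv), $(z,\tau)$ are coordinates on each piece of the tube between reflections. The coordinate changes have derivatives bounded by powers of $1/\delta$.

Extend $m$ off $p=0$ independently of $E$. It is invariant under reflection, $|m|\le\delta^{-C}$, and $\lambda\lesssim1/R$ on its support.

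Now $-Hm=\partial_\tau m$. The first three factors are nondecreasing in $\tau$, and the third produces the flux to be estimated. The derivative of the last factor is supported in $\mathcal G'\cap\{r\gtrsim\delta\}$. By Lemma 5.1(c) and (6.4), each tube contributes $O(\delta^{-C}R^{-\gamma_0})$.

For $N_0>N_1$, at most $\delta^{-C}$ tubes cover the set in the statement. Choose $\kappa_2$ so small that the total is $O(\delta)$. ∎

#### Step 3c: little energy reaches the tip

We claim that, for every fixed $C_3$,
$$\text{the squared norm of }\nu^{1/2}\psi(\hat\varepsilon/\varepsilon)U\text{ on }r\le C_3\rho\text{ is }O(\Lambda^{-2}). \tag{6.5}$$
If $E<0$, the operator is coercive near the tip. Pairing with a cutoff at radius $\rho$ gives (6.5), since the commutator has size $\hbar/\rho=\Lambda^{-1}$.

Let $E>0$. Let $W(x;t,E,w)$ be the transform of $\psi(\hat\varepsilon/\varepsilon)U$ by the tangential factor of $T_Q$. This factor is the same for all boxes of scale $\varepsilon$. Freeze the coefficients of $P$ at $(0,t,E,w)$. On $r\lesssim R\hbar$ this makes a relative error $O(\hbar^{1/2})$.

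After a linear change of $x$ that makes the wavenumber $1$, we have
$$(\Delta+1)W=\phi\quad\text{for }r\lesssim R,$$
in a sector of angle $\alpha'$ close to $\alpha$. Normalize $W$ so that flux corresponds to $\int(r+\Lambda)^{-1}|W|^2$. Below, squared norms are also integrated in $(t,E,w)$. Then $\|W\|^2\lesssim R$ and $\|\phi\|^2_{H^{-1}}\lesssim\hbar R$.

Truncate the sector at a radius comparable to $R$ for which $1$ is at distance $\gtrsim R^{-2}$ from the Dirichlet spectrum. Such a radius exists by scaling, since only $O(R^2)$ eigenvalues are involved. Solving the Dirichlet problem removes $\phi$ and changes $W$ by a term of squared norm $O(\hbar R^5)$. This is $O(\delta)$ when $\kappa_1\ll\kappa$. So we may separate variables, as on an exact cone [CT]:
$$W=\sum_{i\ge1}c_iJ_{\omega_i}(r)\sin(\omega_i\theta),\qquad\omega_i=i\pi/\alpha' .$$

On the modes with $\omega_i\ge C\Lambda$, $C$ large, the equation is coercive in the region $r\lesssim\Lambda$ under consideration. As for $E<0$, they contribute $O(\Lambda^{-2})$.

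For each of the remaining $O(\Lambda)$ modes, use the incoming test function
$$g_i=R^{-3/2}\chi_0(r/R)e^{-\mathrm ir}\sin(\omega_i\theta),\qquad0\le\chi_0\in C_c^\infty(1,2),\quad\chi_0\not\equiv0.$$
Since $\Lambda^2\ll R$, the asymptotics
$$J_\omega(r)=(2/\pi r)^{1/2}\big(\cos(r-\tfrac{\omega\pi}2-\tfrac\pi4)+O(\omega^2/r)\big)$$
give $|c_i|\lesssim|\langle W,g_i\rangle|$. Moreover,
$$\|g_i\|^2\asymp R^{-1},\qquad|g_i|^2\lesssim R^{-3},\qquad\|(D_x+x/r)g_i\|\lesssim(\Lambda/R)\|g_i\| .$$
So the wave packet transform of $g_i$ has all but a fraction $O(R^{-1/2})$ of its mass within $R^{-1/4}$ of the radially incoming points. It has a fraction $O(\delta^{1/2})$ over the directions in $S$ or outside the sector. For small $\kappa_2$, the rest lies well inside the neighbourhood of Lemma 6.1.

Write $\langle W,g_i\rangle$ as the sum over cells of the inner products of the wave packet transforms, and split it in this way. Cauchy–Schwarz, Lemma 6.1 and Lemma 5.1(a) give
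$$\|c_i\|^2\lesssim\delta+\delta^{1/2}+R^{-1/2}\lesssim\delta^{1/2}.$$
Since $|J_\omega|\le1$, these modes contribute at most $C\Lambda^{-1}\cdot\Lambda^2\cdot\Lambda\delta^{1/2}=C\Lambda^{-2}$. This proves (6.5).

#### Step 3d: the rest of the region

Return to the variables rescaled at scale $\varepsilon$. We now insert a factor $\chi_+(r/C\rho)$ in each $m_0$. By (6.5), its derivative is supported in a set of flux $O(\Lambda^{-2})$. We first show that
$$\mu(r\le R_0,\ 1\le|E|\le2)\lesssim\Lambda^{-\gamma_0}. \tag{6.6}$$

For $E<0$, use (6.3) with $m_0=1$ and $\varphi=x\cdot\xi$. This function is invariant under reflection, and $H\varphi=\frac32|\xi|^2-E+o(1)$. For $E>0$ in case (I), use $m_0=1$ and $\varphi=v\cdot\xi$.

For $E>0$ in case (II), take $F=(0,-|F|)$. We begin with the nearly vertical rays. Choose $c$ small, and then $c',\eta\ll c^2$. On $\Sigma\cap\{|\xi_1|\le2c,\ x_2\le\eta\}$ we have $|\xi_2|\ge\frac12$, so this set has a rising and a falling component. Put
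$$m_0=a(\theta)\,\chi_-\Big(\frac{\xi_1^2-c'\xi_2}{c^2}\Big)\chi_1,\qquad\varphi=-\xi_2 .$$
Here $\chi_1$ equals $\chi_+(x_2/\eta)$ on the falling component and $1$ elsewhere. The cutoff $a$ vanishes near the faces, and equals $1$ outside small sectors about them, contained in $x_2<0$.

The last two factors of $m_0$ do not increase along $H$. Where $a$ varies on the support of $m_0$, the ray is rising, so $e_j\cdot\xi\le-c$. These points lie in a compact subset of $\mathcal G$. By (6.3) and (6.4), the set $\{|\xi_1|\le c/2,\ x_2\ge\eta\}$ has measure $O(\Lambda^{-\gamma_0})$ on bounded sets.

Now take $m_0=1$ and $\varphi=x_1\xi_1+k_0(x_2)\xi_2$, where $k_0'\ge0$, $k_0\le2\eta$, and $k_0(x_2)=x_2$ for $x_2\le\eta$. Near the faces $\varphi=x\cdot\xi$. Outside the set just estimated,
$$H\varphi=\xi_1^2+k_0'\xi_2^2-|F|k_0+o(1)$$
has a positive lower bound. So (6.3) proves (6.6).

It remains to bound the flux through each shell $r\asymp r_0$, where $C\rho\le r_0\ll1$. Only $E>0$ occurs on $\Sigma$ there. Use the Morawetz symbol
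$$A=\frac{x\cdot\xi}{\langle x\rangle},\qquad\langle x\rangle^2=G_0^{-1}x\cdot x+r_0^2,\qquad G_0=G|_{x=0}.$$
It is bounded and invariant under reflection. We have $H(x\cdot\xi)=G_0\xi\cdot\xi+O(r)$ and $H\langle x\rangle^2=2x\cdot\xi+O(r^2)$. Therefore
$$HA\ge r_0^2\langle x\rangle^{-3}G_0\xi\cdot\xi-C .$$
Apply Lemma 5.1(c) to $-A\,\chi_+(r/C\rho)$ times a fixed cutoff in $(r,t,E,w)$. The error terms are bounded by (6.5) and (6.6). Each shell thus has flux $O(\Lambda^{-\gamma_0})$, and there are $O(|\log h|)$ shells.

### Step 4: the outgoing region

Return to the original variables. There remains $\mathcal O=\Sigma\cap\{b\ge c_0/2,\ |E|\le c_3\ell^2\}$, on which $H_p\hat\varepsilon\ge c$.

Let $\varepsilon_1$ be a large multiple of $\varepsilon_*$. Let $\hat\varepsilon_1$ be a smooth nondecreasing function of $\hat\varepsilon$, constant for $\hat\varepsilon\le2\varepsilon_1$ and equal to $\hat\varepsilon$ for $\hat\varepsilon\ge4\varepsilon_1$. For $8\varepsilon_1\le\varepsilon\ll\varepsilon_0$ and large $C$, put
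$$m=\chi_-\Big(\frac{|(t,w)|+C\hat\varepsilon_1}{\varepsilon_0}\Big)\chi_-\Big(\frac{\hat\varepsilon}\varepsilon\Big).$$

- On $\mathcal O\cap\{\hat\varepsilon\ge4\varepsilon_1\}$ we have $H_pm\le0$, and $-H_pm\gtrsim1/\varepsilon$ on a shell $\hat\varepsilon\asymp\varepsilon$, $|(t,w)|\le\varepsilon_0/4$.
- On the rest of $\hat\varepsilon\ge4\varepsilon_1$ we have $|H_pm|\lesssim\nu$, and Steps 1 and 3 apply.
- On $\hat\varepsilon\le4\varepsilon_1$ we have $|H_pm|\lesssim1$, and (6.2) applies.

It therefore suffices to bound $\int(-H_pm)\,d\mu$ from above. Write $m=m'+m''$ with $m'=\chi_-(\hat\varepsilon/2\varepsilon_1)m$. Lemma 5.1(c) applies to $m''\chi_+(r\hat\varepsilon/C\Lambda h)$, and the extra cutoff costs only the tip fluxes (6.5).

The symbol $m'$ is independent of $\xi$, so $\mathrm{Op}(m')$ preserves $H^1_0$. The identity $\mathrm{Im}\langle PU,\mathrm{Op}(m')U\rangle=O(h^\infty)$ thus has no boundary terms. Its principal symbol is
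$$H_pm'=\partial_\xi p\cdot\partial_xm'+O(1+|\xi|^2/\varepsilon_1^2).$$
The second term contributes $O(h^{1/4})$ by (6.2). The first is affine in $\xi$ and supported in boxes with $r\asymp\varepsilon_1^2$, so Lemma 5.1(b) applies to it. Hence $\int H_pm'\,d\mu=O(\Lambda^{-\gamma_0})$.

### Conclusion of the proof

Sum over the $O(|\log h|)$ scales. Near $0$, the total flux in $\hat\varepsilon\ge C\varepsilon_*$, together with the weighted norms on the tip cells, is $O(\Lambda^{-\gamma_0}|\log h|^3)$.

Let $\varphi_0'$ be a cutoff with sufficiently small support. By Lemma 5.1(a), (5.1) and (6.2), the same bound holds for $\|\nu_{C_0'}^{1/2}\mathrm{Op}(\varphi_0')U\|^2$ when $C_0'$ is large. This proves Proposition 4.1 with $\gamma=\kappa_2\gamma_0/20$. ∎

## 7. Main results on wavefront sets

**Proof of Theorem 1.1.** The bound in Proposition 4.1 holds trivially for $s=-1$. If $\mathrm{WF}(u)$ missed $\mathcal I$ near $q$, iteration would give it for every $s$, with a cutoff depending on $s$. Then $q$ would lie in no $\mathrm{WF}^s(u)$.

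So there are points $z_k\in\mathrm{WF}(u)\cap\mathcal I$ tending to $q$. From each, follow a backward ray in $\mathrm{WF}(u)$. By (4.2) and the sentence after it, the ray stays in $\mathcal I$, and $\tilde\ell$ grows at least linearly along it. So it exists for a time $\tau_0$ independent of $k$, and
$$c|\tau|\le\ell\le\ell(z_k)+C|\tau|.$$
The tangential variables are uniformly Lipschitz in $\tau$. A subsequence converges, locally uniformly on $(-\tau_0,0)$, to a ray in $\mathrm{WF}(u)$ that tends to $q$ and has $|x|\ge c\tau^2$. For the reversed statement, apply this to $\bar u$ at $-q$. ∎

**Proof of Corollary 1.3.** Conditions (A) and (B) hold at all nearby glancing points. By Theorem 1.1, a fixed neighbourhood of $q$ misses every $\mathrm{WF}^s(u)$. ∎

**Proof of Corollary 1.4.** Here $\alpha>\pi$, $F\ne0$ and $F\cdot n_j\ge0$, which gives (A). If $F\cdot n_j=0$, the face is planar, which gives (B). No face bends a ray by gliding. A transversally reflected ray moves away from a supporting plane, so it cannot reach the edge. Hence a ray arriving at $q$ is straight, and it is the tangent line. ∎

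**Proof of Theorem 1.2.** It suffices to construct families $u_h$ that satisfy the Dirichlet condition, have norms of polynomial size, solve the equation to $O(h^\infty)$, and concentrate only at glancing points of the edge, including $q$. For a suitable power $N_2$, the lacunary sum $\sum_kh_k^{N_2}u_{h_k}$, with $h_k=2^{-k^2}$, is then the required solution.

(1) Here $\alpha<\pi$ and $-F\cdot x\ge cr$ on $K$. Use the normal form of Section 4.1. The Dirichlet operator
$$\mathsf H(t)=\tfrac12G(t,0)D_X\cdot D_X-F(t,0)\cdot X$$
has a simple lowest eigenvalue $E_0(t)$, with rapidly decreasing eigenfunction $\phi_t$.

Write $w=(y',\eta')$, and substitute $x=h^{2/3}X$ and $y'=h^{1/2}Y'$. Conjugate by $\exp(-\mathrm ih^{-1/3}\int_0^tE_0)$. Taylor expansion of the symbols in $(x,E,w)$ gives
$$h^{-2/3}P\sim(\mathsf H-E_0)+h^{1/3}(D_t+L_2)+\sum_{j\ge3}h^{j/6}L_j .$$
The $L_j$ are differential operators, of order at most two in $X$, with coefficients polynomial in $(X,Y')$. The operator $L_2$ acts only in $X$.

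We solve with a series $\sum h^{j/6}(a_j(t,Y')\phi_t+u_j^\perp)$, where $u_j^\perp\perp\phi_t$ and $a_0\neq0$. Since $K$ is convex and the potential is confining, $\mathsf H-E_0$ is invertible on the complement of $\phi_t$, from $H^2\cap H^1_0$ to $L^2$, with arbitrary polynomial weights. The equation of order $j$ determines $u_j^\perp$. The solvability condition of order $j+2$ is a linear ordinary differential equation in $t$ for $a_j$, which we solve with Schwartz data in $Y'$. Borel summation gives $u_h$, concentrated on $x=E=w=0$.

(2) By (1) we may assume $F=-an_1$ with $a\ge0$. Take the Lorentzian symbol
$$p=\eta_1\eta_2+\tfrac12|\xi|^2+\tfrac12|\eta''|^2-(F\cdot x)\eta_2^2,$$
where $y=(y_1,y_2,y'')$, and let $q$ have $\eta=(0,1,0)$. Then $e^{\mathrm iy_2/h}\phi$ solves the wave equation if
$$\big(hD_{y_1}-\tfrac12h^2\Delta_{x,y''}-F\cdot x\big)\phi=0 .$$

For $a>0$, separate variables. In $x\cdot n_1$ use the first Dirichlet Airy eigenfunction, of width $h^{2/3}$. In $(x\cdot e_1,y'')$ use a freely evolving Gaussian of width $h^{1/2}$, centred at $(h^{1/4},0)$. For $a=0$, use a Gaussian centred on the bisector of $K$ at distance $h^{1/4}$ from the tip.

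In both cases, cutting off in $x$ at distance $h^{1/3}$ from the centre makes an error $O(h^\infty)$ and gives the Dirichlet condition on both faces. The resulting family concentrates at glancing points of the edge. ∎
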